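\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\smallskip\par\noindent{\bf #1}}

\title{Asymptotic stability of ground states in the energy space for 2D and 3D
defocusing Schr\"odinger equations with any subcritical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the defocusing nonlinear Schr\"odinger equation in two and three
space dimensions with a potential that has one bound state. For every $L^2$ subcritical
power, the long range ones included, we prove that each solution which is small in $H^1$
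converges to a single, possibly zero, ground state. The data need not be localized or
symmetric. Ground states of arbitrary size are also asymptotically stable in $H^1$,
provided that their linearization has no embedded eigenvalue. The proof uses no dispersive
estimate for the linearized flow. In two dimensions, where the classical Morawetz
inequality fails, it rests on a Morawetz inequality whose radius is adapted to the
solution, an induction on scales, and an almost conserved quadratic form.
\end{abstract}

\section{Introduction}

This paper concerns the behavior as $t\to\pm\infty$ of finite energy solutions of the
defocusing nonlinear Schr\"odinger equation with a potential,
\begin{equation}\label{nls}
i\partial_tu=[-\Delta+V(x)]u+g(u),\qquad g(u)=|u|^{p-1}u,\qquad u(0)=u_0\in H^1(\R^d),
\end{equation}
where
\begin{equation}\label{range}
d=2\ \text{ and }\ 1<p<3,\qquad\text{or}\qquad d=3\ \text{ and }\ 1<p\le3 .
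\end{equation}
The range \eqref{range} contains all the $L^2$ subcritical powers $p<1+4/d$. Equations of
this type model a repulsive Bose gas in a trap of finite depth, and light in a
self-defocusing wave guide.

If $-\Delta+V$ has a negative eigenvalue, then \eqref{nls} has a family of ground states
$e^{-iEt}\psi_E(x)$. The question of asymptotic stability is whether a solution that starts
near this family settles down to one of its members. Its study began with Soffer and
Weinstein \cite{SW}; see also \cite{PW} for small ground states and \cite{BP,Cu,CT} for
large ones. For data that are only small in $H^1$, the answer is positive when
$p\ge1+4/d$, by Gustafson, Nakanishi and Tsai \cite{GNT} for $d=3$ and by Mizumachi
\cite{Mi} for $d=2$. Their proofs use Strichartz estimates, which do not close for smaller
$p$. Kirr and Zarnescu \cite{KZ} reached $p>5/2$ for $d=2$, and Kirr and M{\i}zrak
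\cite{KM} reached $p>2$ for $d=3$. These two papers allow both signs of the nonlinearity and
give decay rates, but the data must also be small in some $L^\ell$ with $\ell<2$. On the
line, Cuccagna and Maeda \cite{CM} proved local convergence of small $H^1$ solutions for all
$p>1$, by combining a virial inequality of Kowalczyk, Martel and Mu\~noz \cite{KMM} with
Kato smoothing. They list low powers in dimension $d\ge2$ as an open problem.

Our main result, Theorem \ref{main}, establishes asymptotic stability in $H^1$ in the whole
range \eqref{range}. For small data in two dimensions the hypotheses on $V$ are those of
\cite{KZ}. The convergence holds globally in space, and it includes the powers
$p\le1+2/d$, for which the radiation is not expected to be asymptotically free. The theorem
also covers large ground states, an extension proposed in \cite{KZ,KM}. For these we assume,
as is customary, that the linearization has no embedded eigenvalues. The absence of
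internal modes and of threshold resonances is proved. The defocusing sign cannot be dropped,
see Remark \ref{sharp}. To our knowledge, no asymptotic stability result in the energy space
was previously available for \eqref{nls} with $d\ge2$ and $p<1+4/d$.

We start from the scheme of \cite{KMM,CM}, in which a Morawetz inequality at a large radius
$R$ is coupled with a linear estimate near the origin. Our linear estimate, Theorem
\ref{lin1}, is proved by compactness. In three dimensions this is enough for local decay.
In two dimensions the Morawetz identity contains a term of the wrong sign, and three more
steps are needed.

First, the nonlinearity absorbs the bad term whenever the radiation is larger than the
scale invariant amplitude $R^{-2/(p-1)}$. By adapting $R(t)$ to the solution we count, for
each $R$, the time intervals of length $R^2$ on which this happens. Second, on the other
intervals the radiation is close to a free wave, and this gives an estimate at a smaller
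scale. The method is modeled on partial regularity theory, see for example \cite{CKN}.
Induction on scales shows that the local norm of the radiation is in $L^q_t$, for a fixed
$q>(p+3)/2$. Third, since $q>2$, this does not control the mass exchanged with the ground
state, whose rate is quadratic in the radiation. We remove the quadratic part with a
conserved quantity of the linearized flow. What remains has any order less than
$\min\{3,p+1\}$, and $(p+3)/2<\min\{3,p+1\}$ holds exactly when $1<p<3$.

Time dependent Morawetz weights in low dimensions go back to Nakanishi \cite{Na}. Soffer and
Stewart \cite{SS} used them on the line in the presence of a potential, and also exploited
the defocusing term. To pass from local to global decay we prove a radial version, for
$d=2,3$ and nonradial solutions, of their exterior form of the interaction Morawetz estimate
of \cite{CGT,PV}. We then conclude as Visciglia \cite{Vi} did for $V=0$.

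\bigskip
\noindent{\bf Notations:} $H=-\Delta+V$, $\jb{x}=(1+|x|^2)^{1/2}$, $B_R=\{|x|<R\}$;

$\langle f,h\rangle=\int\bar fh\,dx$, and $\|f\|$ is the $L^2$ norm; $L^2_s$ is the space
with norm $\|f\|_s=\|\jb{x}^sf\|$;

$\kappa=\min\{1,p-1\}$ and $\gamma=4/(p-1)$;

$\vec w=(\Re w,\,i\Im w)$ for a complex valued function $w$;

$\chi$ is a smooth nonincreasing function on $[0,\infty)$, equal to $1$ on $[0,1]$ and to
$0$ on $[2,\infty)$.

\section{Preliminaries. The manifold of ground states.}

{\bf (H1)} The real potential $V$ satisfies:
\begin{itemize}
\item[(i)] $|V(x)|\le C\jb{x}^{-\rho}$ for some $\rho>3$;
\item[(ii)] zero is a regular point of $H$, that is, $Hv=0$ has no nonzero solution in
$L^\infty$ if $d=2$, and none in $\bigcap_{s>1/2}L^2_{-s}$ if $d=3$;
\item[(iii)] $H$ has a single negative eigenvalue $E_0$. We denote its positive normalized
eigenfunction by $\psi_0$.
\end{itemize}
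We fix $\nu\in(0,1)$ with $3+2\nu\le\rho$ and put $\sigma=3/2+\nu$. Then $V$ maps
$L^2_{-\sigma}$ into $L^2_\sigma$.

For each $u_0\in H^1$, problem \eqref{nls} has a unique solution
$u\in C(\R,H^1)\cap C^1(\R,H^{-1})$. It conserves mass and energy and is bounded in $H^1$,
see \cite{Ca}. By \eqref{range}, $g$ is continuous from $H^1$ to $L^2$, and its real
differential satisfies
\begin{equation}\label{Dg}
|Dg(z)-Dg(z')|\le C|z-z'|^\kappa(1+|z|+|z'|),\qquad z,z'\in\mathbb C .
\end{equation}

By a {\it ground state} we mean either a solution of
\begin{equation}\label{ev}
H\psi+g(\psi)=E\psi
\end{equation}
with $E<0$ and $0<\psi\in H^2$, or the trivial pair $(\psi,E)=(0,E_0)$. Fix a ground state
$(\psi_*,E_*)$ of any size. Put $\omega=-E_*$ and $r_*=\|\psi_*\|$. Let $\phi=\psi_*/r_*$ if
$r_*>0$, and $\phi=\psi_0$ otherwise. Define
$$P=1-\phi\langle\phi,\cdot\rangle,\qquad L_-=H+\omega+\psi_*^{p-1},\qquad
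L_+=H+\omega+p\,\psi_*^{p-1}.$$
By (iii) and the min-max principle, $H+\psi_*^{p-1}\ge H$ has at most one negative
eigenvalue, counted with multiplicity. This eigenvalue is $E_*$, with eigenfunction $\phi$.
Therefore
\begin{equation}\label{gap}
L_-\phi=0,\qquad L_+\ge L_-\ge\omega P .
\end{equation}
Our second hypothesis excludes embedded eigenvalues of the linearization.

\bigskip
\noindent{\bf (H2)} For $\tau>\omega$ the system $L_+\Phi_1=\tau\Phi_2$,
$L_-\Phi_2=\tau\Phi_1$ has no nonzero solution in $H^2\times H^2$.

\begin{remark}\label{auto}
If $\psi_*=0$ then (H2) always holds. Indeed $(H+\omega\mp\tau)(\Phi_1\pm\Phi_2)=0$, while
$H\ge-\omega$, and by (i) and Kato's theorem $H$ has no positive eigenvalue
\cite[Theorem XIII.58]{RS}.
\end{remark}

The next two statements are of a standard type. We include their proofs because $g$ has
little regularity and $\psi_*$ is not assumed small.

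\begin{proposition}\label{branch}
There are $c_0>0$, a rotation invariant neighborhood $\mathcal U\subset\mathbb C$ of
$\{|a|=r_*\}$, a $C^1$ map $Q:\mathcal U\to Y=e^{-c_0\jb{x}}H^2$ and a continuous function
$E(|a|)<0$ such that $(Q(a),E(|a|))$ solves \eqref{ev}, and
$$\langle\phi,Q(a)\rangle=a,\quad Q(e^{i\theta}a)=e^{i\theta}Q(a),\quad
Q(r_*)=\psi_*,\quad E(r_*)=E_*,\quad DQ(r_*)[i]=i\phi .$$
For $r>0$ we have $Q(r)>0$, and $\|Q(r)\|$ is strictly increasing in $r$. Away from $a=0$,
both $Q$ and $E$ are locally $C^{1,\kappa}$.
\end{proposition}

\pf{Proof:} For small $c_0$ the eigenfunction $\phi$ belongs to $Y$, and $-\Delta+\omega$ is
an isomorphism from $Y$ onto $Y_0=e^{-c_0\jb{x}}L^2$. For real valued
$k\in Y\cap\phi^\perp$ consider
$$F(k,E,\mu)=(H-E)(\phi+k)+\mu g(\phi+k)\in Y_0 .$$
This map is $C^{1,\kappa}$, by \eqref{Dg} and $Y\subset L^\infty$. It vanishes at
$(0,E_*,r_*^{p-1})$, where its differential in $(k,E)$ is $(k,e)\mapsto L_+k-e\phi$. This
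is a compact perturbation of the isomorphism $(k,e)\mapsto(-\Delta+\omega)(k+e\phi)$, and it
is injective by \eqref{gap}. The implicit function theorem gives $k$ and $E$ as
$C^{1,\kappa}$ functions of $\mu$.

Set $\mu=|a|^{p-1}$ and $Q(a)=a(\phi+k(\mu))$. If $r_*=0$ then $k(0)=0$, and $Q$ is $C^1$ at
$a=0$ too. For $r>0$, $Q(r)$ is an eigenfunction of $H+|Q(r)|^{p-1}$ with a negative
eigenvalue, which must be the lowest one. Hence $Q(r)$ has a strict sign, and this sign is
that of $\langle\phi,Q(r)\rangle=r$. Finally, since $k$ is small,
$\frac d{dr}\|Q(r)\|^2=2r\big(1+\|k\|^2+(p-1)\mu\langle k,k'\rangle\big)>0$. $\Box$

\begin{lemma}\label{orb}
For every small $\eps>0$ there is $\eps_0>0$ such that, if
$\|u_0-\psi_*\|_{H^1}\le\eps_0$ and $a(t)=\langle\phi,u(t)\rangle$, then for all $t\in\R$
\begin{equation}\label{dec}
u(t)=Q(a(t))+\eta(t),\qquad\langle\phi,\eta(t)\rangle=0,\qquad
\big||a(t)|-r_*\big|+\|\eta(t)\|_{H^1}\le\eps .
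\end{equation}
\end{lemma}

\pf{Proof:} The functional
$\mathcal S(u)=\langle u,(H+\omega)u\rangle+\frac2{p+1}\int|u|^{p+1}$ is conserved. The
convexity of $s\mapsto s^{(p+1)/2}$ and \eqref{gap} give
$$\mathcal S(u_0)-\mathcal S(\psi_*)=\mathcal S(u)-\mathcal S(\psi_*)
\ge\langle u,L_-u\rangle\ge c\|Pu\|_{H^1}^2 .$$
So $Pu$ is uniformly small in $H^1$, and $|a|^2=\|u_0\|^2-\|Pu\|^2$ is close to $r_*^2$.
It follows that $\eta=Pu-PQ(a)$ is small. $\Box$

\section{The Main Result}

If $d=3$ let $q=2$. If $d=2$ fix $q$ such that
\begin{equation}\label{q}
\frac{p+3}2<q<2+\kappa .
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{range} and (H1). Let $\psi_*=0$, or let $\psi_*$ be a ground state of any size
that satisfies (H2). Then there is $\eps_0>0$ with the following property. Whenever
$$\|u_0-\psi_*\|_{H^1}\le\eps_0,$$
the solution of \eqref{nls} has the decomposition \eqref{dec}, and the limits
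$r_\pm=\lim_{t\to\pm\infty}|a(t)|$ exist. There is a real $C^1$ function $\Theta$ with
$\dot\Theta(t)\to E(r_\pm)$ as $t\to\pm\infty$ such that
\begin{equation}\label{conv}
\lim_{t\to\pm\infty}\big\|u(t)-e^{-i\Theta(t)}Q(r_\pm)\big\|_{L^\ell(\R^d)}=0
\end{equation}
for $2<\ell<\infty$ if $d=2$, and for $2<\ell<6$ if $d=3$. In addition,
\begin{equation}\label{sum}
\sum_{n\in\mathbb Z}b_n^q<\infty,\qquad\text{where}\quad
b_n^2=\int_n^{n+1}\|\jb{x}^{-\sigma}\eta(t)\|_{H^1}^2\,dt .
\end{equation}
\end{theorem}

\begin{remark}
The case $\psi_*=0$ describes all small solutions, and so gives the asymptotic stability of
all small ground states, under (H1) alone. Condition (H1)(ii) is used only in that case. We
do not verify (H2) for large ground states. We also make no claim about decay rates or
about scattering of $\eta$.
\end{remark}

\begin{remark}\label{sharp}
For the focusing nonlinearity $-|u|^{p-1}u$, with $d=2$, $1<p<3$ and $V$ radial, small
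solutions need not converge to ground states, even locally in space. To see this, minimize
$\langle v,Hv\rangle-\frac2{p+1}\int|v|^{p+1}$ over the $H^1$ functions
$v=e^{i\arg x}v_1(|x|)$ with $\|v\|\le\eps$. If $v\neq0$ is supported in an annulus, the
value at $\lambda v(\lambda x)$ is at most $C\lambda^2-c\lambda^{p-1}$ for small $\lambda$.
So the infimum is negative. By the Gagliardo--Nirenberg inequality, negative energy forces
$\|v\|_{H^1}\le C\eps$. The class embeds compactly in $L^{p+1}$ because $|v|$ is radial.
Hence there is a nonzero minimizer. It yields an arbitrarily small periodic solution
$e^{-iEt}v$ which is not a rotation of a ground state.
\end{remark}

\pf{Proof of Theorem \ref{main}.} By Lemma \ref{orb} we may assume \eqref{dec}, with
$\eps\le1$ as small as we wish. Constants may depend on $p,q,V,\nu,\psi_*$. Put
$$b(t)=\|\eta(t)\|_{-\sigma},\qquad m=\dot a+iE(|a|)a .$$
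From \eqref{ev} and $DQ(a)[ia]=iQ(a)$ we get
\begin{equation}\label{eta}
i\partial_t\eta+\Delta\eta=g(\eta)+f,\qquad
f=V\eta+\big[g(Q(a)+\eta)-g(Q(a))-g(\eta)\big]-iDQ(a)[m].
\end{equation}

We first compare \eqref{eta}, on bounded sets, with a linear equation. Here $o(1)$ denotes
quantities that tend to zero with $\eps$, uniformly in $t$. Let $\theta(t)$ be a $C^1$
argument of $a(t)$ if $r_*>0$, and let $\theta(t)=\omega t$ if $r_*=0$. Set
$(w,\tilde a,\tilde m)=e^{-i\theta}(\eta,a,m)$. In both cases $\tilde a=r_*+o(1)$, and
\begin{equation}\label{w}
i\partial_tw=L_+\Re w+iL_-\Im w+(\dot\theta-\omega)w+g_1-iDQ(\tilde a)[\tilde m],
\end{equation}
where $g_1=g(Q(\tilde a)+w)-g(Q(\tilde a))-Dg(\psi_*)w$. By \eqref{Dg},
$|g_1|\le C(y^\kappa+y^2)|w|$ with $y=|Q(\tilde a)-\psi_*|+|w|$. Since $\|y\|_{L^6}=o(1)$,
H\"older's inequality gives
$$\|\jb{x}^{-\sigma-2}g_1\|_{L^{6/5}}\le C\|\jb{x}^{-2}(y^\kappa+y^2)\|_{L^3}\,b=o(1)\,b .$$
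Taking the scalar product of \eqref{w} with $\phi$, we find
\begin{equation}\label{m}
i\tilde m=\langle L_+\phi,\Re w\rangle+o(1)\,b,\qquad\text{so that}\qquad|m|\le Cb .
\end{equation}
It follows that $\dot\theta-\omega=o(1)$, because $\dot\theta+E(|a|)=\Im(m/a)$ when $r_*>0$.
It also follows that the last term of \eqref{w} equals
$-\langle L_+\phi,\Re w\rangle\phi$, up to an error $o(1)b$ in $L^2$. As
$L^{6/5}(B_L)\subset H^{-1}(B_L)$, we obtain for each $L\ge1$
\begin{equation}\label{almost}
\|(i\partial_t-\mathcal L)\vec w\|_{H^{-1}(B_L)}\le C_L\,o(1)\,b,\qquad
\mathcal L(\Phi_1,\Phi_2)=(L_-\Phi_2,\;PL_+\Phi_1).
\end{equation}

Next we estimate $f$. By \eqref{Dg}, the bracket in \eqref{eta} is bounded by
$C|Q(a)|^\kappa(|\eta|+|\eta|^2)$. Since $Q$ decays exponentially,
$\|f\|_\sigma\le Cb+C\|\jb{x}^{-\sigma}\eta\|_{L^4}^2$. We use
$\|v\|_{L^4}^2\le C\|v\|\,\|v\|_{H^1}$ if $d=2$, and $H^1\subset L^4$ if $d=3$. This gives
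\begin{equation}\label{f}
\|f\|_\sigma\le Cb+C(d-2)\,\eps\,\|\nabla\eta\|_{-\sigma}.
\end{equation}

For $L\ge1$ define
\begin{equation}\label{G}
G_L(v)=\int\min\big\{1,(L/|x|)^{1+\nu}\big\}\big(|\nabla v|^2+(d-2)\jb{x}^{-2}|v|^2\big)dx .
\end{equation}

\begin{lemma}\label{local}
For every $\delta>0$ there are $L\ge1$ and $C_L$ such that, if $\eps$ is small enough, then
every compactly supported real Lipschitz function $\varphi(t)$ satisfies
$$\int\varphi^2b^2\,dt\le\delta^2\int\varphi^2G_L(\eta)\,dt+C_L\int\dot\varphi^2b^2\,dt .$$
\end{lemma}

\pf{Proof:} Apply Theorem \ref{lin1} below, with $\delta/2$, to the Fourier transform in
time of $\varphi\vec w$. By Plancherel's theorem and \eqref{almost},
$$\int\varphi^2b^2\le\frac{\delta^2}4\int\varphi^2G_L(\eta)
+C_L\int\big(\dot\varphi^2+o(1)\varphi^2\big)b^2 .$$
Now choose $\eps$ so small that $C_L\,o(1)\le1/2$. $\Box$

\smallskip
The theorem follows from the next three lemmas, which are proved in Section \ref{nonlin}.

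\begin{lemma}\label{decay}
If $\eps$ is small enough then \eqref{sum} holds.
\end{lemma}

\begin{lemma}\label{nf}
Let $d=2$. There is a function $\mathcal N(t)$, defined where $a(t)\ne0$, with the following
property. For each $r_0>0$ there is $C$ such that
\begin{align*}
\big|\mathcal N(t)-\|\eta(t)\|^2\big|&\le Cb(t)^2&&\text{if }|a(t)|\ge r_0,\\
|\mathcal N(n+1)-\mathcal N(n)|&\le Cb_n^q&&\text{if }|a(n)|\ge r_0\text{ and }|a(n+1)|\ge r_0 .
\end{align*}
\end{lemma}

\begin{lemma}\label{ext}
Every $H^1$ solution of \eqref{nls}, of any size, satisfies
$$\lim_{|x_0|\to\infty}\ \sup_{t\in\R}\|u(t)\|_{L^2(x_0+B_1)}=0 .$$
\end{lemma}

Granting them, we treat $t\to+\infty$. The other direction is the same. From \eqref{eta} and
\eqref{f},
\begin{equation}\label{db}
\Big|\frac d{dt}b^2\Big|+\Big|\frac d{dt}\|\eta\|^2\Big|\le C\|\jb{x}^{-\sigma}\eta\|_{H^1}^2,
\qquad\text{hence}\qquad\sup_{[n,n+1]}b\le Cb_n .
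\end{equation}
By Lemma \ref{decay}, $b(t)\to0$. Conservation of mass then gives
\begin{equation}\label{mass}
\|Q(a(t))\|^2+\|\eta(t)\|^2\longrightarrow\|u_0\|^2 .
\end{equation}
If $d=3$, then $\|\eta(t)\|^2$ converges by \eqref{db} and \eqref{sum}. Since $\|Q(r)\|$ is
strictly increasing, $|a(t)|$ converges too. This is the argument of \cite{CM}.

Let $d=2$, and suppose that $\liminf|a|<r_1<r_2<\limsup|a|$. By \eqref{m}, the oscillation of
$|a|$ on $[n,n+1]$ tends to zero. So there are arbitrarily large integers $n_1<n_2$ with
$|a(n_1)|\ge r_2$, $|a(n_2)|\le r_1$, and $|a(n)|\ge r_1/2$ for $n_1\le n\le n_2$. By Lemma
\ref{nf},
$$\big|\,\|\eta(n_2)\|^2-\|\eta(n_1)\|^2\big|\le Cb(n_1)^2+Cb(n_2)^2+C\sum_{n\ge n_1}b_n^q ,$$
which tends to zero as $n_1\to\infty$. This contradicts \eqref{mass}, because
$\|Q(r_2)\|>\|Q(r_1)\|$. Thus $r_+$ exists in both dimensions.

If $r_+>0$, we take $\Theta=-\arg a$ for large $t$, and $\dot\Theta\to E(r_+)$ by \eqref{m}.
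If $r_+=0$, we take $\Theta=E_0t$. In both cases $Q(a(t))-e^{-i\Theta(t)}Q(r_+)\to0$ in $Y$.

Finally, $b(t)\to0$, Lemma \ref{ext} and the decay of $Q$ imply
$\sup_{x_0}\|\eta(t)\|_{L^2(x_0+B_1)}\to0$. A bounded family in $H^1$ with this property
tends to zero in $L^\ell$ for the stated exponents \cite[Lemma I.1]{Li}. This proves
\eqref{conv}. $\Box$

\section{Nonlinear Estimates}\label{nonlin}

We shall use the Morawetz identity in the following form. Let $v\in C(I,H^1)$ solve
$i\partial_tv+\Delta v=F\in C(I,L^2)$. Let $X(t,x)$ be a real vector field, Lipschitz in $t$
and bounded together with its $x$-derivatives. Put $j=\Im(\bar v\nabla v)$ and
$\Gamma_X=2X\cdot\nabla+\dv X$. Then
\begin{equation}\label{mor}
\frac d{dt}\int X\cdot j=\int\partial_tX\cdot j
+2\Re\sum_{k,l}\int\partial_kX_l\,\partial_k\bar v\,\partial_lv
-\frac12\int(\Delta\dv X)|v|^2+\Re\langle F,\Gamma_Xv\rangle ,
\end{equation}
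as one checks by mollifying in $x$ and integrating by parts. Moreover
\begin{equation}\label{sign}
\Re\langle g(v),\Gamma_Xv\rangle=\frac{p-1}{p+1}\int(\dv X)|v|^{p+1}.
\end{equation}

We measure the radiation at scale $R\ge1$ by $D_R(t)=e_R(t)+\tilde e_R(t)$, where
$$e_R=\int_{B_R}\big(|\nabla\eta|^2+R^{-2}|\eta|^2\big),\qquad
\tilde e_R=R\int_{|x|>R}|x|^{-1-\nu}\big(|\nabla\eta|^2+|x|^{-2}|\eta|^2\big).$$
Comparing the weights, and using Hardy's inequality in $B_R$ when $d=3$, we have
\begin{equation}\label{comp}
\|\nabla\eta\|_{1-\sigma}^2\le D_R,\qquad b^2\le R^2D_R,\qquad
G_L(\eta)\le CD_R\ \text{ if }R\ge L^2,
\end{equation}
with $C$ independent of $L$ and $R$.

\begin{lemma}\label{moving}
There are $\bar R$ and $C$ such that the following holds for small $\eps$. Let
$R:\R\to[\bar R,\infty)$ be Lipschitz with $|R\dot R|\le1$, and let it be constant if $d=3$.
Then
$$\int_\R\frac{D_{R(t)}(t)}{R(t)}\,dt\le
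\begin{cases}C+C\displaystyle\int_\R R(t)^{-1-\gamma}dt,&d=2,\\[2mm]C,&d=3.\end{cases}$$
\end{lemma}

\pf{Proof:} Write $y=x/R$, and let $\mathcal M_R=\int X\cdot\Im(\bar\eta\nabla\eta)$ with
$X=\mathbf X(y)$, where
$$\mathbf X(y)=\frac y{|y|}\int_0^{|y|}\chi(s)^2ds\quad(d=2),\qquad
\mathbf X(y)=\frac y{\jb{y}}\quad(d=3).$$
In both cases $|X|\le\min\{2,|x|/R\}$ and $0\le\dv X\le C/R$. Therefore
$$|\langle f,\Gamma_X\eta\rangle|\le CR^{-1}Z,\qquad
Z=\|f\|_\sigma\big(\|\nabla\eta\|_{1-\sigma}+b\big).$$
If $d=3$, then $D\mathbf X\ge\jb{y}^{-3}$ and $-\Delta\dv\mathbf X=15\jb{y}^{-7}$. If $d=2$,
then
$$D\mathbf X\ge\chi(|y|)^2,\quad\dv\mathbf X\ge c\jb{y}^{-1},\quad
|\Delta\dv\mathbf X|\le C\jb{y}^{-3},\quad|\partial_tX|\le2R^{-2}\chi(|y|)^2 .$$
In the latter case \eqref{mor} and \eqref{sign} give
$$R\dot{\mathcal M}_R\ge e_R+\int\jb{y}^{-1}\Big(c|\eta|^{p+1}-C(R\jb{y})^{-2}|\eta|^2\Big)dx-CZ .$$
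By Young's inequality the expression in parentheses is at least $-C(R\jb{y})^{-2-\gamma}$. So
the integral is at least $-CR^{-\gamma}$. In both dimensions we have obtained
\begin{equation}\label{one}
\dot{\mathcal M}_R\ge R^{-1}\big(c\,e_R-CZ-C(3-d)R^{-\gamma}\big).
\end{equation}

The radii $R_k=\max\{R,2^k\}$ also satisfy the hypotheses. Let
$\mathcal M=\sum_{k\ge0}2^{-k\nu}\mathcal M_{R_k}$, so that $|\mathcal M|\le C$. We claim
that $\sum_k2^{-k\nu}R_k^{-1}e_{R_k}\ge cR^{-1}D_R$. Indeed, for $|x|<R$ use the term $k=0$,
and for $|x|>R$ use the term with $2^{k-1}\le|x|<2^k$. Summing \eqref{one}, and using
\eqref{f}, \eqref{comp} and the smallness of $\eps$, we get
\begin{equation}\label{all}
\dot{\mathcal M}\ge R^{-1}\big(cD_R-Cb^2-C(3-d)R^{-\gamma}\big).
\end{equation}

Apply Lemma \ref{local} with $\varphi=R^{-1/2}\min\{1,(T-|t|)_+\}$. If $\bar R\ge L^2$, then
$b\le1$ and \eqref{comp} give
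$$\int_{-T}^T\frac{b^2}R\le C\delta^2\int_{-T}^T\frac{D_R}R
+C_L\bar R^{-4}\int_{-T}^T\frac{b^2}R+C'_L .$$
Choose $\delta$ small in terms of the constants in \eqref{all}, and then $\bar R$ so large
that $C_L\bar R^{-4}\le1/2$. Integrate \eqref{all} over $[-T,T]$, absorb the term with
$b^2$, and let $T\to\infty$. $\Box$

\smallskip
For $d=3$, Lemma \ref{decay} follows at once from Lemma \ref{moving} and \eqref{comp}.
Until further notice let $d=2$, so that $\gamma>2$. Let $\mathcal J(R)$ be the family of
intervals $[nR^2,(n+1)R^2]$, $n\in\mathbb Z$, and put
$$A_J=\frac1{|J|}\int_JD_R(t)\,dt\qquad\text{for }J\in\mathcal J(R).$$
The next lemma counts the intervals on which the nonlinearity matters.

\begin{lemma}\label{count}
Let $\eps$ be as in Lemma \ref{moving}. For each $\alpha>0$ there is $C_\alpha$ such that,
for every $R\ge\bar R$, at most $C_\alpha R^{\gamma-1}$ intervals $J\in\mathcal J(R)$
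satisfy $A_J>\alpha R^{-\gamma}$.
\end{lemma}

\pf{Proof:} Let $U$ be the union of $n$ such intervals, and set
$R(t)^2=R^2+\operatorname{dist}(t,U)$. Then $\int R(t)^{-1-\gamma}dt\le CnR^{1-\gamma}$, so
Lemma \ref{moving} gives
$$n\alpha R^{1-\gamma}\le C'+C'nR^{1-\gamma}.$$
This proves the claim for $\alpha\ge2C'$.

For smaller $\alpha$, fix $0<s<\min\{2,\gamma-2\}$ and let $K\ge1$ be an integer. With
$v(y)=\eta(KRy)$, the H\"older and Sobolev inequalities give
$$D_R\le D_{KR}+\int_{B_{KR}}\frac{|\eta|^2\,dx}{\max\{R,|x|\}^2}
\le D_{KR}+K^s\int_{B_1}|y|^{s-2}|v|^2dy\le CK^sD_{KR}.$$
Hence, if $A_J>\alpha R^{-\gamma}$, the interval $\hat J\in\mathcal J(KR)$ containing $J$
satisfies $A_{\hat J}>c\alpha K^{\gamma-2-s}(KR)^{-\gamma}$. For large $K=K(\alpha)$ the
first case bounds the number of such $\hat J$. Each of them contains $K^2$ intervals $J$.
$\Box$

\smallskip
On the remaining intervals we can pass from the scale $R$ to the scale $R/K$. It is essential
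that the constant does not depend on $K$.

\begin{lemma}\label{step}
There is $C_*$ with the following property. For each integer $K\ge8$ there are $\alpha>0$
and $R_K'$ such that the following holds if $\eps$ is small, depending on $K$. Let
$R\ge R_K'$, and let $J\in\mathcal J(R)$ and its two neighbors $J_\pm$ satisfy
$$A:=A_{J_-}+A_J+A_{J_+}\le3\alpha R^{-\gamma}.$$
Then
$$K^{-2}\sum_{J'\in\mathcal J(R/K),\ J'\subset J}A_{J'}^2\le C_*A^2 .$$
\end{lemma}

\pf{Proof:} In this proof $C$ is independent of $K$. Put $\delta=K^{-4}$, and define
$\alpha$ by $(3\alpha)^{(p-1)/2}=\delta$. We may assume that $A>0$ and, after a translation
in time, that $J=[0,R^2]$. Let $I_1=[-3/4,7/4]$ and $I_2=[-1/2,3/2]$.

{\it Rescaling.} The function $v(s,y)=A^{-1/2}\eta(R^2s,Ry)$ solves
$$i\partial_sv+\Delta v=\mu g(v)+F,\qquad\mu=R^2A^{(p-1)/2}\le\delta,\qquad
F=R^2A^{-1/2}f(R^2s,Ry).$$
We regard $b$ and $D_R$ as functions of $s$. Then
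$$\int_{-1}^2\|v\|_{H^1(B_1)}^2ds\le A^{-1}\int_{-1}^2D_R\,ds=1 .$$
Apply Lemma \ref{local} with a function $\varphi$ that equals $1$ for $s\in I_1$, vanishes
for $s\notin[-1,2]$, and has $|d\varphi/dt|\le4R^{-2}$. By \eqref{comp}, for large $R$,
$$\int_{I_1}b^2ds\le\big(C\delta^2+16C_LR^{-2}\big)A\le C\delta^2A .$$
Returning to the variable $x$, and using \eqref{f} and $\sigma>1$, we have
$$\int_{B_1}|F|\,dy\le CA^{-1/2}b,\qquad
\int_{B_1}|F|\big(|v|+|y||\nabla v|\big)dy\le CA^{-1}b\,\big(b+D_R^{1/2}\big).$$
Consequently
\begin{equation}\label{Fsmall}
\int_{I_1}\int_{B_1}|F|\big(1+|v|+|y||\nabla v|\big)\,dy\,ds\le C\delta .
\end{equation}

{\it Approximation by a free wave.} Fix a smooth function $0\le\zeta_0\le1$, supported in the
interior of $I_1\times B_1$ and equal to $1$ on $I_2\times B_{1/2}$. Let $\zeta=\zeta_0^4$.
Since $\Im(\bar vg(v))=0$,
$$\frac d{ds}\|\zeta_0v\|^2\le C\|v\|_{H^1(B_1)}^2+2\int_{B_1}|F||v|,$$
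and so $\sup_s\|\zeta_0v\|\le C$. The inequality
$\|\zeta_0v\|_{L^4}^4\le C\|\zeta_0v\|^2\|\zeta_0v\|_{H^1}^2$ gives $\iint\zeta|v|^4\le C$.
As $p<3$, we deduce
\begin{equation}\label{Nsmall}
\iint\zeta|v|^{p+1}\le C,\qquad\iint|F_1|\le C\delta,\qquad
\text{where }F_1=\zeta(\mu g(v)+F).
\end{equation}
We have $(i\partial_s+\Delta)(\zeta v)=F_0+F_1$, with
$F_0=(i\partial_s\zeta+\Delta\zeta)v+2\nabla\zeta\cdot\nabla v$. The function $F_0$ vanishes
on $I_2\times B_{1/2}$, and $\|F_0\|_{L^2_{s,y}}\le C$.

Let $\Pi$ be convolution in $y$ with a standard mollifier supported in $B_{K^{-2}}$. Let
$\mathcal K$ be the free Duhamel operator \eqref{duh}. Put $h=\mathcal K\Pi F_0$ and
$$z=\zeta v-h=(1-\Pi)(\zeta v)+\mathcal K\Pi F_1 .$$
Since $\|1-\Pi\|_{H^1\to L^2}\le CK^{-2}$ and $\|\Pi\|_{L^1\to L^2}\le CK^2$,
\begin{equation}\label{z}
\|z\|_{L^2(I_1\times\R^2)}\le CK^{-2}+CK^2\delta\le CK^{-2}.
\end{equation}
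Since $h=\Pi\mathcal KF_0$ and $\sup_s\|\mathcal KF_0\|\le C$, we have $|h|\le CK^2$ and
$|\nabla h|\le CK^4$. By Lemma \ref{free},
\begin{equation}\label{h}
\int_{I_1}\int_{B_r}|\nabla h|^2\le Cr\quad(r>0),\qquad\sup_y\int_{I_1}|h(s,y)|^4ds\le C .
\end{equation}
In particular $\int_{I_1}\|z\|_{H^1(B_1)}^2ds\le C$.

{\it The gradient of $z$.} Fix a smooth function $0\le\vartheta\le1$, supported in $I_2$ and
equal to $1$ on $[0,1]$. Let $X=\vartheta(s)\chi(8|y|)\mathbf X(Ky)$. On the support of $X$
we have $z=v-h$ and $(i\partial_s+\Delta)z=\mu g(v)+F$. Moreover
\begin{gather*}
DX\ge K\vartheta\mathbf 1_{B_{1/K}}-C,\qquad|X|\le C\min\{1,K|y|\},\qquad|\partial_sX|\le C,\\
|\dv X|\le CK,\qquad|\Delta\dv X|\le CK^3 .
\end{gather*}
Integrate \eqref{mor}, written for $z$, over $I_2$. The left side gives zero. The term with
$\partial_sX$ is $O(1)$. By \eqref{z}, so is the term with $\Delta\dv X$. In the last term
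write $\Gamma_Xz=\Gamma_Xv-\Gamma_Xh$. By \eqref{sign}, \eqref{Fsmall} and \eqref{Nsmall},
$$\Big|\int\Re\langle\mu g(v)+F,\Gamma_Xv\rangle\,ds\Big|\le CK\delta,\qquad
\int|\langle\mu g(v)+F,\Gamma_Xh\rangle|\,ds\le CK^4\delta .$$
Both are $O(1)$. We conclude that
\begin{equation}\label{gz}
K\int_0^1\int_{B_{1/K}}|\nabla z|^2\le C .
\end{equation}

{\it Conclusion.} For large $R$ we have
$\tilde e_{R/K}\le K^{-1}\tilde e_R+K^2(K/R)^\nu e_R\le K^{-1}D_R$. Also
$e_{R/K}=A\int_{B_{1/K}}(|\nabla v|^2+K^2|v|^2)$. So $A^{-1}D_{R/K}\le Z_1+Z_2$ for
$s\in[0,1]$, where
$$Z_1=\frac{D_R}{KA}+2\int_{B_{1/K}}\big(|\nabla z|^2+|\nabla h|^2+K^2|z|^2\big),\qquad
Z_2=2K^2\int_{B_{1/K}}|h|^2 .$$
By \eqref{z}--\eqref{gz}, $\int_0^1Z_1\le C/K$ and $\int_0^1Z_2^2\le C$. The intervals $J'$
correspond to the $K^2$ equal subintervals $I'$ of $[0,1]$. Hence
$$K^{-2}\sum_{J'}\frac{A_{J'}^2}{A^2}\le K^2\sum_{I'}\Big(\int_{I'}(Z_1+Z_2)\Big)^2
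\le2K^2\Big(\int_0^1Z_1\Big)^2+2\int_0^1Z_2^2\le C.\qquad\Box$$

\pf{Proof of Lemma \ref{decay} for $d=2$.} By \eqref{q}, $q<4$ and
$$\beta:=\gamma(q/2-1)-1>0 .$$
By H\"older's inequality, the conclusion of Lemma \ref{step} implies
\begin{equation}\label{stepq}
\sum_{J'\subset J}|J'|A_{J'}^{q/2}\le C_1|J|\big(A_{J_-}^{q/2}+A_J^{q/2}+A_{J_+}^{q/2}\big),
\end{equation}
with $C_1\ge1$ independent of $K$. Fix $K\ge8$ such that $K^\beta>3C_1$. This determines
$\alpha$ and $\eps$. Fix $n_0$ with $K^{n_0}\ge\max\{\bar R,R_K'\}$.

For $n\ge n_0$, call $J\in\mathcal J(K^n)$ {\it light} if $A_J\le\alpha K^{-n\gamma}$, and
{\it heavy} otherwise. Given $T>0$, let $\mathcal F_n$ consist of the intervals of
$\mathcal J(K^n)$ that meet $[-T-2K^{2n},T+2K^{2n}]$. Put
$$\Sigma_n=\sum_{J\in\mathcal F_n\ \rm light}|J|A_J^{q/2}.$$

Let $n>n_0$, and let $J'\in\mathcal F_{n-1}$ be light. The interval $J\in\mathcal J(K^n)$ that
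contains $J'$ belongs to $\mathcal F_n$, and so do its neighbors $J_\pm$. By \eqref{stepq},
the intervals $J'$ for which $J_-,J,J_+$ are all light contribute at most $3C_1\Sigma_n$ to
$\Sigma_{n-1}$. By Lemma \ref{count}, the other intervals $J'$ have total length at most
$3C_\alpha K^{n(\gamma+1)}$. Since they are light, they contribute at most
$CK^{n(\gamma+1)-n\gamma q/2}=CK^{-n\beta}$. From here on $C$ may depend on $K$, but not on
$n$ or $T$. Thus
$$\Sigma_{n-1}\le3C_1\Sigma_n+CK^{-n\beta}.$$
If $K^{2N}\ge T$, then $\mathcal F_N$ has at most eight elements, so
$\Sigma_N\le CK^{N(2-\gamma q/2)}\le CK^{-N\beta}$. Iterating down from such an $N$, we get
$$\Sigma_{n_0}\le C\sum_{n\ge n_0}(3C_1K^{-\beta})^n<\infty,$$
uniformly in $T$. Only finitely many intervals of $\mathcal J(K^{n_0})$ are heavy. Therefore
$\sum_{J\in\mathcal J(K^{n_0})}A_J^{q/2}<\infty$, and \eqref{sum} follows from \eqref{comp}.
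$\Box$

\pf{Proof of Lemma \ref{nf}.} With the operators $T_r$ of Theorem \ref{lin2}, define
$$N_r(w)=\langle\vec w,(1+T_r)\vec w\rangle=\|w\|^2+\langle\vec w,T_r\vec w\rangle,\qquad
\mathcal N(t)=N_{|a|}\Big(\frac{\bar a}{|a|}\,\eta\Big).$$
The first inequality follows from Theorem \ref{lin2}(c).

For the second, multiply $u$ by a constant phase so that $a(n)=r\ge r_0$. This does not change
$\mathcal N$. For $t\in[n,n+1]$ put $(\hat a,\hat\eta)=e^{iE(r)(t-n)}(a,\eta)$ and
$$w=e^{iE(r)(t-n)}u-Q(r)=Q(\hat a)-Q(r)+\hat\eta .$$
By \eqref{m} and \eqref{db}, $\big||a|-r\big|\le Cb_n$ on $[n,n+1]$. Hence
$|d\hat a/dt|\le|m|+C|E(|a|)-E(r)|\le Cb_n$, and $|\hat a-r|\le Cb_n$. So the function
$W=\jb{x}^{-\sigma}w$ is bounded in $H^1$ and satisfies
\begin{equation}\label{W}
\sup_{[n,n+1]}\|W\|\le Cb_n,\qquad\int_n^{n+1}\|W\|_{H^1}^2dt\le Cb_n^2 .
\end{equation}

Let $L^r_\pm$ be the operators $L_\pm$ associated with $(Q(r),E(r))$. Then
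$$i\partial_tw=L_+^r\Re w+iL_-^r\Im w+g_2,\qquad g_2=g(Q(r)+w)-g(Q(r))-Dg(Q(r))w .$$
Without $g_2$ this is the equation $i\partial_t\vec w=\mathcal A_r\vec w$, which conserves
$N_r$ by Theorem \ref{lin2}(a). Duhamel's formula, Theorem \ref{lin2}(c) and
$\Im\langle w,g(w)\rangle=0$ therefore give
$$\Big|\frac d{dt}N_r(w)\Big|\le2|\Im\langle w,g_2\rangle|+C\|w\|_{-3\sigma}\|g_2\|_{-3\sigma}
\le C\|W\|\big(\|g_2-g(w)\|_\sigma+\|g_2\|_{-3\sigma}\big).$$
By \eqref{Dg},
$$|g_2|+|g(w)|\le C|w|^{1+\kappa}(1+|w|),\qquad|g_2-g(w)|\le CQ(r)^\kappa|w|(1+|w|).$$
Since $2<q<2+\kappa$, a geometric mean of these bounds gives
$$|g_2-g(w)|\le CQ(r)^{2+\kappa-q}\,|w|^{q-1}(1+|w|).$$
Also $|g_2|\le C(|w|^{q-1}+|w|^3)$. By the exponential decay of $Q(r)$ and Sobolev's
inequality,
$$\|g_2-g(w)\|_\sigma+\|g_2\|_{-3\sigma}\le C\|W\|_{H^1}^{q-1}.$$
As $q-1<2$, \eqref{W} now yields
\begin{equation}\label{dN}
|N_r(w(n+1))-N_r(w(n))|\le Cb_n^q .
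\end{equation}

Clearly $N_r(w(n))=\mathcal N(n)$. At $t=n+1$, Proposition \ref{branch} gives
$$w=DQ(r)[\hat a-r]+\hat\eta+e,\qquad\|e\|_\sigma\le Cb_n^{1+\kappa}.$$
The first term is a real linear combination of $Q'(r)$ and $iQ(r)$. Since $L^r_-Q(r)=0$ and
$L^r_+Q'(r)=E'(r)Q(r)$, the corresponding vector lies in $\ker\mathcal A_r^2$. By Theorem
\ref{lin2}(b) and (c),
$$N_r(w)=N_r(\hat\eta+e)=N_r(\hat\eta)+O(b_n^{2+\kappa}).$$
To pass from $N_r(\hat\eta)$ to $\mathcal N(n+1)$ we replace $r$ by $|\hat a|$ and rotate
$\hat\eta$ by the angle $-\arg\hat a=O(b_n)$. This leaves $\|\hat\eta\|^2$ unchanged. By
Theorem \ref{lin2}(c), it changes the term with $T_r$ by $O(b_n^{2+\kappa})$. Together with
\eqref{dN}, this proves the lemma. $\Box$

\pf{Proof of Lemma \ref{ext}.} Now $d\in\{2,3\}$, $r=|x|$, and constants may depend on
$\sup_t\|u\|_{H^1}$. Define
$$\varrho=\int_{|x|=r}|u|^2dS,\quad\mathsf J=\int_{|x|=r}\Im(\bar u\,\partial_ru)\,dS,\quad
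\mathsf T=\int_{|x|=r}|\partial_ru|^2dS,\quad M=\int_{B_r}|u|^2dx .$$
Then $\partial_rM=\varrho$, $\partial_tM=-2\mathsf J$, $\mathsf J^2\le\varrho\mathsf T$, and
$$\int_{|x|=r}\partial_r|u|^2dS=\partial_r\varrho-\frac{d-1}r\varrho .$$
In particular $\varrho\le C$ for $r\ge1$.

Let $R(t)\ge1$ be Lipschitz with $|R\dot R|\le1$, and put $\vartheta=1-\chi(r/R(t))$. We
claim that
\begin{equation}\label{inter}
\int_\R\int_0^\infty\vartheta^4(\partial_r\varrho)^2\,dr\,dt\le C+C\int_\R R(t)^{-3}dt .
\end{equation}
We apply \eqref{mor} to $u$ with $X=\vartheta^4M\,x/r$, and compute as if $u$ were smooth. To
justify this, replace $u$ throughout by a spatial mollification. The latter solves
\eqref{nls} up to an error that tends to zero in $L^2$, uniformly on bounded time intervals.
The contributions of this error to \eqref{mor} and to $\partial_tM$ vanish in the limit, and
the left side of \eqref{inter} is lower semicontinuous.

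We have $|X|\le C$ and $0\le\dv X\le C$, and $X=0$ on $B_R$. By \eqref{sign} and (H1)(i), the
last term of \eqref{mor} is at least $-CR^{-3}$. The angular derivatives contribute a
nonnegative amount to the second term. What remains of the first two terms is
$$\int\Big[2\vartheta^4(\varrho\mathsf T-\mathsf J^2)
+M\big(\mathsf J\,\partial_t\vartheta^4+2\mathsf T\,\partial_r\vartheta^4\big)\Big]dr
\ge-CR^{-2}\int\varrho\,\partial_r\vartheta^4\,dr\ge-CR^{-3},$$
because $|\partial_t\vartheta^4|\le2R^{-1}\partial_r\vartheta^4$.

The third term equals
$\frac12\int(\partial_r\dv X)\big(\partial_r\varrho-\frac{d-1}r\varrho\big)dr$, and
$$\partial_r\dv X=\vartheta^4\partial_r\varrho+O\big(r^{-1}\vartheta^3\varrho+r^{-2}\vartheta^2\big).$$
Write $Z^2=\int\vartheta^4(\partial_r\varrho)^2dr$. By Cauchy's inequality, the third term is
at least
$$\frac14Z^2-C\int r^{-2}\vartheta^2\varrho^2dr-CR^{-3}.$$
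Moreover
$$\int r^{-2}\vartheta^2\varrho^2dr=-\int M\,\partial_r\big(r^{-2}\vartheta^2\varrho\big)dr
\le CR^{-3/2}Z+CR^{-3}.$$
Thus the bounded quantity $\int X\cdot j$ has derivative at least $\frac18Z^2-CR^{-3}$, and
\eqref{inter} follows.

Suppose that the lemma fails. Then $\|u(t_n)\|_{L^2(x_n+B_1)}\ge c$ along a sequence with
$|x_n|\to\infty$. Since $u\in C(\R,L^2)$, we must have $|t_n|\to\infty$. Passing to a
subsequence, we may assume that $|x_n|\ge2^{n+3}$ and that the $t_n$ are at distance at least
$2$ from each other. Choose
$$R(t)^2=\min_n\big\{|x_n|^2/16+|t-t_n|\big\}.$$
Then $\int R^{-3}dt\le C\sum|x_n|^{-1}<\infty$, and $2R(t)\le|x_n|-2$ for $|t-t_n|\le1$.

The local mass $\int\chi(|x-x_n|)|u|^2dx$ has a uniformly bounded time derivative. So there is
$c'\in(0,1)$ such that $\sup_{r\ge|x_n|-2}\varrho(t,r)\ge c'$ whenever $|t-t_n|\le c'$. On the
other hand
$$\sup_{r\ge2R}\varrho^{3/2}\le\frac32\int_{2R}^\infty\varrho^{1/2}|\partial_r\varrho|\,dr\le CZ .$$
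Each $n$ therefore contributes at least a fixed positive amount to the left side of
\eqref{inter}. This is a contradiction. $\Box$

\section{Linear Estimates}

It remains to prove the three linear results used above. The first concerns the operator
$\mathcal L$ of \eqref{almost} and the functional $G_L$ of \eqref{G}. Its proof follows the
compactness argument commonly used for the limiting absorption principle, but no radiation
condition is needed.

\begin{theorem}\label{lin1}
Assume (H1) and (H2). For every $\delta>0$ there is $L\ge1$ such that
$$\|\Phi\|_{-\sigma}^2\le\delta^2G_L(\Phi)+L\,\|(\mathcal L-\tau)\Phi\|_{H^{-1}(B_L)}^2$$
for all $\tau\in\R$ and all $\Phi=(\Phi_1,\Phi_2)\in H^1\times H^1$ with
$\Phi_1,\Phi_2\perp\phi$.
\end{theorem}

\pf{Proof:} Let $\mathcal X$ be the space of functions for which
$$\|v\|_{\mathcal X}^2=\|v\|_{-\sigma}^2+\|\nabla v\|^2+(d-2)\|v\|_{-1}^2$$
is finite, the last term being absent if $d=2$. Compactly supported $H^1$ functions are dense
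in $\mathcal X$. For $d=3$ use the cutoffs $\chi(|x|/n)$. For $d=2$ first truncate the real
and imaginary parts to make $v$ bounded. Then use the cutoffs $\chi(n^{-1}\log\jb{x})$, whose
gradients tend to zero in $L^2$. Applying $P$, we see that $H^1\cap\phi^\perp$ is dense in
$\mathcal X\cap\phi^\perp$.

If the theorem fails, there are $\tau_n$ and $\Phi^n$ with
$$\|\Phi^n\|_{-\sigma}=1,\qquad G_n(\Phi^n)\le\delta^{-2},\qquad
\|(\mathcal L-\tau_n)\Phi^n\|_{H^{-1}(B_n)}\to0 .$$
Let $s=(3+\nu)/2<\sigma$. The sequence $\Phi^n$ is bounded in $L^2_{-s}$. For $d=3$ this is
clear from \eqref{G}. For $d=2$, integrating
$\dv(x\jb{x}^{-2s})=(2-2s)\jb{x}^{-2s}+2s\jb{x}^{-2s-2}$ against $|v|^2$ gives
$$(s-1)\|v\|_{-s}^2\le s\|v\|_{-s-1}^2+\|v\|_{-s}\|\nabla v\|_{1-s},$$
which suffices because $s+1\ge\sigma$ and $\|\nabla v\|_{1-s}^2\le G_n(v)$.

By Rellich's theorem, a subsequence converges strongly in $L^2_{-\sigma}$ and weakly in
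$H^1_{\rm loc}$. Its limit $\Phi$ is nonzero and has components in
$\mathcal X\cap\phi^\perp$. Since $\tau_n\Phi^n$ is bounded in $H^{-1}_{\rm loc}$, the numbers
$\tau_n$ are bounded. So we may assume $\tau_n\to\tau$. Then, for some $\lambda\in\mathbb C$,
\begin{equation}\label{lim}
L_-\Phi_2=\tau\Phi_1,\qquad L_+\Phi_1=\tau\Phi_2+\lambda\phi .
\end{equation}
We show that this forces $\Phi=0$.

Changing the sign of $\Phi_2$ if necessary, assume $\tau\ge0$. The functions
$\xi_\pm=\Phi_1\pm\Phi_2$ satisfy $(-\Delta+\omega\mp\tau)\xi_\pm\in L^2_\sigma$. Hence
$\xi_-\in L^2_\sigma\cap H^2$. If $\tau\ne\omega$, the equation and $\nabla\xi_+\in L^2$ give
$\xi_+\in H^{-1}$, then $\xi_+\in H^1$, and then $\xi_+\in H^2$.

{\it Case $\tau>\omega$.} Apply (H2) to $(\Phi_1,\Phi_2+\lambda\phi/\tau)$. This pair
vanishes, and since $\Phi_2\perp\phi$ we get $\Phi=0$.

{\it Case $0\le\tau<\omega$.} By \eqref{gap} and \eqref{lim},
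$$\omega\|\Phi\|^2\le\langle\Phi_1,L_+\Phi_1\rangle+\langle\Phi_2,L_-\Phi_2\rangle
=2\tau\Re\langle\Phi_1,\Phi_2\rangle\le\tau\|\Phi\|^2,$$
so $\Phi=0$.

{\it Case $\tau=\omega$.} The form $\mathfrak q(v)=\int|\nabla v|^2+(V+\psi_*^{p-1})|v|^2$ of
$L_--\omega$ is continuous on $\mathcal X$. By \eqref{gap} and density it is nonnegative on
$\mathcal X\cap\phi^\perp$. The system \eqref{lim} reads
$$(L_+-\omega)\Phi_1=-\omega\xi_-+\lambda\phi,\qquad(L_--\omega)\Phi_2=\omega\xi_-.$$
The right sides are in $L^2_\sigma$, so by density we may test the two equations with $\Phi_1$
and $\Phi_2$ respectively. Adding the results gives
$$\mathfrak q(\Phi_1)+\mathfrak q(\Phi_2)+(p-1)\int\psi_*^{p-1}|\Phi_1|^2+\omega\|\xi_-\|^2=0 .$$
Hence $\Phi_1=\Phi_2$, and both vanish if $\psi_*>0$.

If $\psi_*=0$, then $v=\Phi_2\in\mathcal X$ solves $Hv=0$, and $Vv\in L^1\cap L^2$. When
$d=3$ we get $v=-(4\pi|x|)^{-1}*(Vv)$, which lies in $L^2_{-s'}$ for all $s'>1/2$. When $d=2$,
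testing with $1\in\mathcal X$ gives $\int Vv=0$. The function
$v-\frac1{2\pi}\log|x|*(Vv)$ is harmonic with gradient in $L^2+L^4$, so it is a constant $c$.
Thus
$$v(x)=c+\frac1{2\pi}\int\log\frac{|x-y|}{\jb{x}}\,V(y)v(y)\,dy .$$
The kernel is bounded in absolute value by $C+\log\jb{y}+\log_+(1/|x-y|)$, and
$Vv\in L^2_\sigma$. So $v$ is bounded. In both dimensions (H1)(ii) gives $v=0$. $\Box$

\smallskip
The second result provides a conserved quantity of the linearized flow that differs from the
mass by a localized quadratic form. It is built from the difference of the spectral
projections onto the two halves of the continuous spectrum. Buslaev and Perelman \cite{BP}
observed that this difference is a constant matrix up to a localized operator, and used this
fact to handle the modulation of the phase.

For $0<r\in\mathcal U$, let $L^r_\pm$, $\omega_r$, $\phi_r$, $P_r$ be the objects of Section 2
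for the ground state $(Q(r),E(r))$. They satisfy \eqref{gap}. Put
$$\mathcal A_r=\begin{pmatrix}0&L^r_-\\L^r_+&0\end{pmatrix},\qquad
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
The operator $\mathcal A_r$ is a bounded perturbation of the self-adjoint operator
$\mathcal B_r=\sigma_1L^r_-$. So it generates a group $e^{-it\mathcal A_r}$ on
$L^2\times L^2$.

\begin{theorem}\label{lin2}
There are bounded self-adjoint operators $T_r$ on $L^2\times L^2$ such that:
\begin{itemize}
\item[(a)] the form $\langle\Phi,(1+T_r)\Phi\rangle$ is invariant under $e^{-it\mathcal A_r}$;
\item[(b)] $1+T_r$ vanishes on $\ker\mathcal A_r^2$;
\item[(c)] for each $s\ge0$, and for $r,r'$ in a compact subinterval of
$\mathcal U\cap(0,\infty)$,
$$\|T_r\|_{L^2_{-s}\to L^2_s}\le C,\qquad\|T_r-T_{r'}\|_{L^2_{-s}\to L^2_s}\le C|r-r'|^\kappa .$$
\end{itemize}
\end{theorem}

\pf{Proof:} Shrinking $\mathcal U$, we can fix $c$ with $0<c<\inf_r\omega_r$. Let $\zeta$
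range over the two lines $\pm c+iy$, $y\in\R$. We claim that for every $s\in\R$
\begin{equation}\label{res}
\|(\mathcal A_r-\zeta)^{-1}\|_{L^2_s\to L^2_s}+\|(\mathcal B_r-\zeta)^{-1}\|_{L^2_s\to L^2_s}
\le C_s|\zeta|^{-1}.
\end{equation}
The resolvent of $\sigma_1(-\Delta+\omega_r)$ obeys this bound, since its symbol and all the
derivatives of the symbol are $O(|\zeta|^{-1})$. A Neumann series then gives \eqref{res} for
large $|\zeta|$.

For bounded $\zeta$ and $s\ge0$, the Fredholm alternative and continuity in $(r,\zeta)$
reduce \eqref{res} to injectivity on $H^2\times H^2$. If $\mathcal A_r\Phi=\zeta\Phi$, then
$\Phi_1=\zeta^{-1}L^r_-\Phi_2$ is orthogonal to $\phi_r$. By \eqref{gap},
$$\omega_r\big(\|\Phi_1\|^2+\|P_r\Phi_2\|^2\big)
\le\langle\Phi_1,L^r_+\Phi_1\rangle+\langle\Phi_2,L^r_-\Phi_2\rangle
=2\,\Re\zeta\;\Re\langle\Phi_1,P_r\Phi_2\rangle .$$
Since $c<\omega_r$ we get $\Phi_1=0$, and then $\Phi_2=\zeta^{-1}L^r_+\Phi_1=0$. The same
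argument applies to $\mathcal B_r$. The case $s<0$ follows by duality, because
$\mathcal A_r^*=\sigma_1\mathcal A_r\sigma_1$. This proves \eqref{res}.

Define
$$S_r=\lim_{\Lambda\to\infty}\frac1{2\pi}\sum_\pm\int_{-\Lambda}^\Lambda(\mathcal A_r\mp c-iy)^{-1}dy .$$
With $\mathcal B_r$ in place of $\mathcal A_r$, the spectral theorem shows that the strong
limit exists and equals
$\frac12[\operatorname{sgn}(\mathcal B_r-c)+\operatorname{sgn}(\mathcal B_r+c)]=\sigma_1P_r$.
By the resolvent identity and \eqref{res}, $S_r$ exists as well, and $\sigma_1S_r=1+T_r$ with
$$T_r=(P_r-1)-\frac1{2\pi}\sum_\pm\int_\R\sigma_1(\mathcal A_r-\zeta)^{-1}
(\mathcal A_r-\mathcal B_r)(\mathcal B_r-\zeta)^{-1}dy,\qquad\zeta=\pm c+iy .$$
The only nonzero entry of $\mathcal A_r-\mathcal B_r$ is $(p-1)Q(r)^{p-1}$. By Proposition
\ref{branch}, this is a $\kappa$-H\"older function of $r$ with values in
$\jb{x}^{-2s}L^\infty$. Also $\omega_r$ and $\phi_r\in L^2_s$ are locally Lipschitz in $r$. So
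(c) follows from \eqref{res} and the resolvent identity.

The adjoint of $\sigma_1(\mathcal A_r-\zeta)^{-1}$ is
$\sigma_1(\mathcal A_r-\bar\zeta)^{-1}$, so $T_r$ is self-adjoint. The group
$e^{-it\mathcal A_r}$ commutes with $S_r$. It also preserves the form
$\langle\Phi,\sigma_1\Psi\rangle$, because $\sigma_1\mathcal A_r$ is symmetric. This gives (a).

Finally, on $\ker\mathcal A_r^2$ we have
$(\mathcal A_r-\zeta)^{-1}=-\zeta^{-1}-\zeta^{-2}\mathcal A_r$. The integrals of $\zeta^{-1}$
over the two segments cancel, and the integral of $\zeta^{-2}$ over each line is zero. This
gives (b). $\Box$

\smallskip
The last result concerns the free equation in the plane. Let
\begin{equation}\label{duh}
\mathcal KF(s)=-i\int_{-\infty}^se^{i(s-s')\Delta}F(s')\,ds' .
\end{equation}
The first estimate below is the local smoothing estimate of Kenig, Ponce and Vega \cite{KPV}.
We include its short proof.

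\begin{lemma}\label{free}
Let $F\in L^2(\R,H^2(\R^2))$ be supported in $[-1,2]\times B_2$, and let $h=\mathcal KF$. Then
for all $r>0$ and $y\in\R^2$
$$\int_{-1}^2\int_{B_r}|\nabla h|^2\le Cr\|F\|_{L^2_{s,y}}^2,\qquad
\|h(\cdot,y)\|_{L^4(-1,2)}\le C\|F\|_{L^2_{s,y}} .$$
\end{lemma}

\pf{Proof:} Let $\hat h(\tau)=\int e^{i\tau s}e^{-s}h(s)\,ds$, and define $\hat F$ in the same
way. Then $(\Delta+k^2)\hat h=\hat F$, where $k^2=\tau+i$ and $\Im k>0$. The kernel of
$(-\Delta-k^2)^{-1}$ is the Hankel function $\frac i4H_0^{(1)}(k|y-y'|)$, which is bounded by
$C|k|^{-1/2}|y-y'|^{-1/2}$. Since $\hat F(\tau)$ is supported in $B_2$, we get
$$|\hat h(\tau,y)|\le C\jb{\tau}^{-1/4}\|\hat F(\tau)\| .$$
The second estimate follows from $H^{1/4}(\R)\subset L^4(\R)$.

Now take in addition the Fourier transform in $y_2$, with dual variable $\xi$. The resulting
equation in $y_1$ has the kernel $e^{ik'|y_1-y_1'|}/(2ik')$, where $k'^2=k^2-\xi^2$ and
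$\Im k'>0$. The $y_1$-derivative of this kernel is bounded by $1/2$. Plancherel's theorem
gives
$$\sup_{y_1}\|e^{-s}\partial_1h\|_{L^2_{s,y_2}}\le C\|F\|_{L^2_{s,y}} .$$
Square this and integrate over $|y_1|<r$. The derivative $\partial_2h$ is treated in the same
way. $\Box$

\end{document}
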